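\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vth}{\vartheta}
\newcommand{\bv}{{\bar v}}
\newcommand{\tC}{\tilde C}
\newcommand{\Eth}{E_{\rm th}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\eh}{\tfrac12}
\newcommand{\hs}[1]{\|#1\|_{2,\hbar}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
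\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Failure of the Classical Limit for Quantum Transport in Periodic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Asch and Knauf conjectured that for every smooth periodic potential on $\bR^d$ the group velocities of the Bloch bands are distributed, as $\hbar\searrow0$, like the classical asymptotic velocities. We disprove this for all sufficiently large $d$ and all lattices. For the potentials constructed here the mean square group velocity stays below its classical value in every energy window above a threshold.

The cause is a correction of order $\hbar^2$ which makes a smooth first integral diffuse. As a result a positive proportion of the Bloch eigenfunctions does not concentrate on single ergodic components.
\end{abstract}

\section{Introduction}
Let $H$ and $X$ be Hermitian matrices. The time average $\bar X$ of $e^{itH}Xe^{-itH}$ is the orthogonal projection of $X$ onto the commutant of $H$, so that
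\begin{equation}\label{pyth}
\tr X^2-\tr\bar X^2=\tr(X-\bar X)^2 .
\end{equation}
If $X$ quantizes a classical constant of motion, one expects this loss to be small compared with the number of states. Egorov's theorem does not decide the matter, since time is sent to infinity before $\hbar$ is sent to zero.

A particle running around a circle above a potential barrier shows what can go wrong. The sign of its momentum is classically conserved, but has expectation zero in every real eigenfunction. This effect rests on a near-degeneracy, and a generic magnetic flux through the circle removes it. One may thus hope that averaging over fluxes always restores the classical picture.\\[2mm]
In a crystal this average is built in. Let $\cL\subset\bR^d$ be a lattice, $\bT:=\bR^d/\cL$, $V\in C^\infty(\bT,\bR)$, and
\[H^\hbar:=\eh D^2+V\quad\mbox{on }L^2(\bR^d),\qquad D:=-i\hbar\nabla .\]
Denote by $E_n^\hbar(k)$ the band functions, $k$ varying over the Brillouin zone $\bT^*$. Equip $\bN\times\bT^*$ with the measure $\lambda^\hbar$, equal to $(2\pi\hbar)^d$ times the product of counting measure and normalized Haar measure. The joint distribution of energy and group velocity is the image $\nu^\hbar$ of $\lambda^\hbar$ under
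\[(n,k)\mapsto\big(E_n^\hbar(k),\hbar^{-1}\nabla_kE_n^\hbar(k)\big)\in\bR^{d+1}.\]
Classically, $H(p,q)=\eh p^2+V(q)$ generates a flow $\Phi^t$ on $\cP:=T^*\bT$, and the time average $\bv$ of $p$ exists almost everywhere. Let $\nu$ be the image of Liouville measure under $(H,\bv)$. Asch and Knauf conjectured (\cite{AK1} and \cite{AK2}, Conjecture 5.1) that
\begin{equation}\label{conj}
w^*\!-\!\lim_{\hbar\searrow0}\nu^\hbar=\nu\qquad\mbox{for all }V\in C^\infty(\bT,\bR).
\end{equation}
They proved this in \cite{AK1} for ergodic motion and for separable potentials. In \cite{AK2} they proved it for every potential near a large energy $E$, up to a relative error $\cO(1/\sqrt E)$. The same correspondence is used in the physics of Hamiltonian ratchets \cite{SDK} and of periodic waveguides \cite{BMPZ}.

Conjecture (\ref{conj}) is a version of the principle of Percival \cite{Pe} and Berry \cite{Be} that most eigenfunctions condense on single classical invariant components. Results in favour of that principle are known for certain quantum maps \cite{MO}, for mushroom billiards \cite{Go} and for KAM tori \cite{GH}. The familiar exceptions, like the one above or the billiards of \cite{Gu}, come from symmetries or degeneracies.\\[2mm]
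Here we show that (\ref{conj}) is false. {\em For every sufficiently large $d$ and every lattice there are a smooth potential and an energy $\Eth$ with
\begin{equation}\label{main}
\limsup_{\hbar\searrow0}\int f(e)|v|^2\,d\nu^\hbar(e,v)<\int f(e)|v|^2\,d\nu(e,v)
\end{equation}
for all continuous, compactly supported $f\geq0$ which do not vanish identically on $(\Eth,\infty)$.} In physical terms, the energy-averaged Drude weight does not have the classical limit. In particular the error term in Thm.\ 5.3 of \cite{AK2} cannot be omitted, however large the energy.\\[2mm]
{\em Sect.\ 2} explains the mechanism. In {\em Sect.\ 3} we realize a large class of quantum maps as return maps of periodic potentials ({\em Thm.\ \ref{thm:real}}). {\em Sect.\ 4} shows that this class can reproduce dynamics on nilmanifolds, and in {\em Sect.\ 5} we solve one such model up to times of order $\hbar^{-4}$. The main result (\ref{main}) is {\em Thm.\ \ref{thm:main}}. The last section draws the consequence for the eigenfunctions and says what remains open.

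\section{Heuristics}
Suppose that an open set of orbits runs along a thin periodic channel, and that the time needed for one period depends on a smooth first integral $I$, with conjugate angle $\vth$. Then $\bv$ is a function of $I$. By (\ref{pyth}), Conjecture (\ref{conj}) requires $I$ to be almost conserved by the quantum evolution for {\em all} times.

Classical integrals may, however, be spoilt by corrections of order $\hbar^2$, see \cite{Hi}. Such a correction can change $I$ in the $n$-th period by $\hbar^2\cos(2\pi\vth_n)$. On a KAM torus the angles $\vth_n$ are quasiperiodic, and these kicks do not accumulate. If instead $\vth_n$ is quadratic in $n$, they add up to a Weyl sum of typical size $\hbar^2\sqrt n$. So $I$ is lost after $\hbar^{-4}$ periods. In high dimensions this is much shorter than the Heisenberg time $\hbar^{1-d}$, and varying the quasimomentum does not help.

To control such long times we need a solvable model. We take a linear kicked rotor as in \cite{GFP}, driven by quantized parabolic maps of tori as in \cite{MR}. Following \cite{Ze}, we lift the tori to Heisenberg nilmanifolds, which makes the symplectic form exact.

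The difficulty is to obtain this model from a {\em potential}. A potential depends on only $d$ variables, whereas the classical dynamics has to be prescribed exactly on an open subset of phase space, and the quantum dynamics up to a high power of $\hbar$. Approximation theorems for shear maps and quantum gates \cite{BT,LB} do not suffice for this, nor do realizations of flows on invariant submanifolds \cite{Ta}.

We use a potential which is separable near each point of the channel, but in orthonormal frames that change along it. By Abel inversion at turning points, each piece of the channel produces an arbitrary function of {\em one} canonical coordinate. Potentials with equal classical actions can have different higher WKB terms, as is known from isochronous wells \cite{Do}. With several turning points we can prescribe these terms, too. Finally, a commutator argument of the kind used for diffeomorphism groups \cite{Ep} shows that finitely many one-variable operations reproduce the model without error.

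\section{Circuits and Periodic Potentials}
We use the semiclassical calculus of \cite{Zw}, with Weyl quantization $\Op$ and a parameter $h$ which will be a fixed multiple of $\hbar$. Linear forms in $z=(x,\xi)\in\bR^{2N}$ are identified with their quantizations. We write $C\equiv C'$ {\em at} $z$ if $(C-C')\Op(a)=\cO(h^\infty)$ for some $a\in C_0^\infty$ with $a(z)\neq0$, and {\em on} $K$ if this holds at all $z\in K$. The meaning of $C\equiv C'+\cO(h^M)$ is analogous. Vectors $u$ are {\em localized} in a compact set $K$ if $(1-\Op(a))u=\cO(h^\infty)\|u\|$ for every $a\in C_0^\infty$ which equals one near $K$.

A {\em gate} is an operator on $L^2(\bR^N)$ of the form
\begin{equation}\label{gate}
\exp\big(if(l)/h+i\eta h\,g(l)\big).
\end{equation}
Here $l$ is a real linear form, and $f,g\in C^\infty(\bR,\bR)$ have polynomially bounded derivatives. The parameter $\eta>0$ is common to all gates. A {\em circuit} is a finite product of gates. It is a unitary Fourier integral operator. Its canonical map, denoted by the same letter, depends neither on $\eta$ nor on the functions $g$.

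Polynomials are linear combinations of powers of linear forms. So $e^{iP/h}$ is a circuit if $P$ is a real polynomial in commuting linear forms. In particular every {\em triangular} polynomial map
\[F:\ x_i\mapsto x_i+P_i(x_1,\ldots,x_{i-1})\qquad(i=1,\ldots,N)\]
defines a circuit $u\mapsto u\circ F^{-1}$, whose canonical map is the cotangent lift of $F$.

We add a variable $t\in\bR$ with momentum $E:=-ih\partial_t$. An {\em extended circuit} is a finite product of gates and of operators $e^{iEl/h}$. It commutes with $E$, and is thus the direct integral of a family $C(E)$ of circuits. Translation by $\ell\in\bR^d$ is denoted by $\cT_\ell$.

\begin{theorem}\label{thm:real}
Let $d=N+1\geq3$, let $C$ be an extended circuit, $\ell\in\cL\setminus\{0\}$, $M\in\bN$ and $R\geq2$. Then there is a $T_0\in\bN$ such that for every small $\delta>0$ some $V\in C^\infty(\bT,\bR)$ has the following property. Put
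\[\hbar=\delta^2h,\qquad\eta=\delta^2,\qquad\Theta:=T_0/\delta,\qquad\tC:=Ce^{i\Theta E/h},\]
\[\cZ:=\{(t,E,z)\mid -R\leq t\leq\Theta+R,\ |E|\leq R,\ |z|\leq R\}.\]
There are an embedding $\kappa:\cZ\to T^*\bR^d$ and an associated Fourier integral operator $W$, microlocally unitary on $\cZ$, such that:
\begin{enumerate}
\item $\kappa(t,E,z)=\Phi^{\delta t}\kappa(0,E,z)$, and $H^\hbar W\equiv\delta\,WE$ on $\cZ$.
\item At the points of $\cZ\cap\tC^{-1}(\cZ)$ with $|t-\Theta|\leq R$
\[\kappa=\cT_\ell\circ\kappa\circ\tC\qquad\mbox{and}\qquad W\equiv e^{i\phi}\cT_\ell W\tC+\cO(h^M),\]
with a real constant $\phi=\phi(h)$.
\item $\kappa(\cZ\cap\{|t-\Theta/2|\leq R\})$ does not meet $\cT_{\ell'}\kappa(\cZ)$ for $\ell'\in\cL\setminus\{0\}$.
\end{enumerate}
\end{theorem}

The proof rests on a one-dimensional inverse problem. Call a smooth path $x:[0,1]\to\bR$ {\em admissible} if
\begin{itemize}
\item $x(\tau)=v\tau+\eh F\tau^2$ and $x(1+\tau)=x(1)+v\tau+\eh F\tau^2$ for small $|\tau|$, with $v\neq0$;
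\item near each of its critical points $x$ is a polynomial of degree two;
\item $|\ddot x|$ takes at least $M+1$ different values at the critical points.
\end{itemize}
The formula $U(x(\tau)):=-\eh\dot x(\tau)^2$ defines along the path {\em local potentials} for which $x$ is an orbit of energy zero. Different passages through the same place use different potentials. Near the end points and the turning points $U$ is affine, and we continue it as such.

Now propagate for unit time, using on short time steps the local potentials, and translate back by $x(1)$. Near the point $(x,p)=(0,v)$ this gives a unitary Fourier integral operator which commutes microlocally with
\[P:=\eh(D^2-v^2)-Fx .\]
Since $P$ is microlocally conjugate to a momentum operator, the result equals $e^{iS(P)/\hbar}$ there, with a real symbol $S$. The factor $e^{i(S(\vep)+\vep)/\hbar}$ is the one acquired by a WKB solution of energy $\vep$ when it is continued along the path. Apart from constant Maslov factors, WKB amplitudes are series in $i\hbar$ with real coefficients. Unitarity therefore gives the usual form (cf.\ \cite{Co})
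\begin{equation}\label{Sexp}
S(\vep)\sim\mu\hbar+\sum_{m\geq0}\hbar^{2m}S_m(\vep)
\end{equation}
with a constant $\mu$. As $(0,v)$ is a fixed point, $S_0'(0)=0$.

\begin{lemma}\label{lem:abel}
Let $R>0$, and let real functions $f,g$ vary in a bounded subset of $C^\infty([-R-1,R+1])$. For small $\delta$ one can change the local potentials in $\cO(\delta)$--neighbourhoods of $M+1$ turning points, by $\cO(\sqrt\delta)$ in the $C^1$ norm, so that for $|\vep|\leq R\delta$
\begin{equation}\label{target}
S(\vep)={\rm const}(\hbar)+\delta^2f(\vep/\delta)+\hbar^2g(\vep/\delta)+\cO(\hbar^{2M+2}).
\end{equation}
\end{lemma}
{\bf Proof.}
Consider first one turning point. After a translation and possibly a reflection, $U(x)=\alpha x$ there, with $\alpha>0$. We replace $U$ by an increasing function with inverse $X$, and put $w:=X'$. Thus $w$ equals $1/\alpha$ for sufficiently negative arguments.

In the momentum representation there is no caustic, and the WKB solution is $\exp(\frac i\hbar\int^p\omega)$ with
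\[\omega\sim\sum_{j\geq0}\hbar^j\omega_j,\qquad\omega_0=-X(\vep-\eh p^2).\]
The change of the phase is $\Delta S=-\int_\bR\Delta\omega\,dp$, each term of the integrand having compact support. Denote by $\cI^s$ the Riemann--Liouville integral of order $s$ from $-\infty$. For even $a$ the integral $\int p^aG(\vep-\eh p^2)\,dp$ is a multiple of $\cI^{(a+1)/2}G(\vep)$, and for odd $a$ it vanishes. In particular
\[\Delta S_0=\sqrt{2\pi}\,\cI^{3/2}(w-1/\alpha).\]

By the transport equations, $\omega_j$ is for $j\geq1$ a linear combination of monomials
\[p^a\,w^b\prod_\nu w^{(k_\nu)}\qquad(a\geq0,\ b\in\bZ,\ k_\nu\geq1),\]
with $w$ evaluated at $\vep-\eh p^2$. The scaling $(x,\hbar)\mapsto(sx,s\hbar)$ shows that they have degree $1-j$ in $w$. The scaling $(x,\vep,p,\hbar)\mapsto(sx,s\vep,s^{1/2}p,s^{3/2}\hbar)$ shows that
\[k:=\sum_\nu k_\nu=\eh(3j+a)-1 .\]
So only even $j=2m$ contribute, and $\cN_m(w):=\cI^{3m-3/2}\Delta S_m$ is for $m\geq1$ a linear combination of the expressions $\cI^k[w^b\prod w^{(k_\nu)}]$. Modulo monomials with at least two differentiated factors, $w^{-2m}w^{(k)}$ is a multiple of $(w^{1-2m})^{(k)}$. Hence for all $m\geq0$
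\begin{equation}\label{Nm}
\cN_m(w)=c_m\,(w^{1-2m}-\alpha^{2m-1})+\cR_m(w),
\end{equation}
where every monomial in $\cR_m$ has at least two differentiated factors, each of order at most $k-1$. For large $r$, $\cR_m$ is therefore a smooth map from $C^r$ to $C^{r+1}$, with vanishing derivative at $w=1/\alpha$.

To find the linear term, note that the unperturbed solution is $u(p)=\exp(i(p^3/6-\vep p)/(\alpha\hbar))$. A perturbation $e^{i\varkappa x}$ of $U$ changes $\omega$ to first order by
\[\frac{u(p-\hbar\varkappa)}{\alpha\,u(p)}=\frac1\alpha\exp\Big(\frac{i\varkappa}\alpha\Big(\vep-\eh(p-\eh\hbar\varkappa)^2-\frac{\hbar^2\varkappa^2}{24}\Big)\Big).\]
After Fourier superposition and expansion in $\hbar$, the shift of $p$ contributes only total derivatives. Thus to first order $\Delta S=\exp(\hbar^2\alpha^2\partial_\vep^3/24)\,\Delta S_0$, and $\cN_m'(1/\alpha)$ is multiplication by
\begin{equation}\label{lin}
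\sqrt{2\pi}\,\frac{\alpha^{2m}}{24^m\,m!}.
\end{equation}

Now take $M+1$ turning points with different slopes $\alpha_0,\ldots,\alpha_M$, and consider the system
\begin{equation}\label{system}
\sum_{i=0}^M\cN_m(w_i)=\cI^{3m-3/2}\sigma_m\qquad(m=0,\ldots,M)
\end{equation}
for $w_i-1/\alpha_i$ in the Banach space of $C^r$ functions on $(-\infty,R+1]$ which vanish on $(-\infty,-R-1]$. By (\ref{lin}) its linearization is, up to non-zero factors in the rows, the Vandermonde matrix of the $\alpha_i^2$. So the inverse function theorem solves (\ref{system}) for all small smooth data $\sigma_m$ which vanish on $(-\infty,-R-1]$. By (\ref{Nm}) and the same invertibility, a small solution of class $C^r$ is of class $C^{r+1}$. It is thus smooth. We cut off the changes of the $X_i$ between $R+\eh$ and $R+1$, which does not affect the energies $\vep\leq R$.

Replacing $w_i$ by $w_i(\cdot/\delta)$ gives $\Delta S_m(\vep)=\delta^{3/2-3m}\sigma_m(\vep/\delta)$. As functions of $\vep/\delta$, the changes required by (\ref{target}) are $\cO(\delta^2)$ for $m=0$, since $S_0'(0)=0$, and $\cO(1)$ for $m\geq1$. After a cutoff between $-R-1$ and $-R$ they correspond to data $\sigma_m=\cO(\sqrt\delta)$ in $C^\infty$. \hfill$\Box$\\[2mm]
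{\bf Proof of Theorem \ref{thm:real}.}\\
{\bf (Coordinates):}
Label the coordinates of $\bR^d$ by $i=0,\ldots,N$, and put $F:=(1,\ldots,1)$, $v:=(1,2,\ldots,d)$. For a unit vector $n$ let
\[P_n:=\eh\big((n\cdot D)^2-(n\cdot v)^2\big)-(n\cdot F)(n\cdot q).\]
The Stark operator $H_0:=\eh(D^2-v^2)-F\cdot q$ is the sum of the $P_n$ over {\em any} orthonormal frame. For the standard frame $(e_i)$, the operators
\[t_i:=(D_i-v_i)/\delta,\qquad E_i:=P_{e_i}/\delta\]
form canonical pairs with Planck constant $h$. So do
\[t:=t_0,\quad E:=\sum_iE_i=H_0/\delta,\qquad x_i:=t_i-t_0,\quad\xi_i:=E_i\quad(i\geq1).\]
This change of coordinates is implemented by a unitary operator $W_0$, made of a Fourier transform, a cubic phase and an affine substitution.\\
{\bf (Elementary gates):}
Call {\em elementary} the operators (\ref{gate}) with $l=E_i$ or $l=t_i-t_j$. The quadratic forms $\xi_i^2$, $x_i^2$ and $(x_i-x_j)^2$ generate the symplectic Lie algebra. So every metaplectic operator on $L^2(\bR^N)$ is, up to a phase, a finite product of elementary gates. By conjugation the same holds for all gates, and for all functions $e^{if(E\pm l)/h}$ with $l\neq0$, since $E_0=E-\sum\xi_i$. As $4El=(E+l)^2-(E-l)^2$, we may write $C$, up to a phase, as a product of $T_0$ elementary gates.

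For $n=(e_i-e_j)/\sqrt2$ we have $n\cdot F=0$, so that
\[P_n/\delta=\eh(v_i-v_j)(t_i-t_j)+\tfrac\delta4(t_i-t_j)^2 .\]
On bounded sets every elementary gate is thus of the form (\ref{gate}) with $l$ replaced by some $P_n/\delta$, where $f,g$ stay bounded in $C^\infty$ as $\delta\searrow0$. We complete $n$ to an orthonormal frame none of whose vectors is orthogonal to $v$.\\
{\bf (The potential):}
Choose a smooth curve $q_*:\bR\to\bR^d$ with $q_*(0)=0$ and $q_*(\tau+T_0)=q_*(\tau)+\ell$, such that
\[q_*(j+\tau)=q_*(j)+v\tau+\eh F\tau^2\qquad(j\in\bZ,\ |\tau|\mbox{ small}),\]
and such that on $[j-1,j]$ the coordinates of $q_*-q_*(j-1)$ in the frame of the $j$-th gate are admissible. This can be done for each coordinate separately. We choose all critical times different, so that $\dot q_*\neq0$.

We may assume that the resulting closed curve in $\bT$ is embedded. Indeed, the conditions survive small periodic perturbations which are constant near the integers and the critical times. With these we first make short arcs around those times disjoint, and then remove the remaining double points by general position, using $d\geq3$.

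Near $q_*(\tau)$ define $V$ as the sum of the local potentials of the $d$ coordinates. Near $q_*(j)$ both adjacent frames give $-\eh v^2-F\cdot(q-q_*(j))$. So $V$ is smooth on a tube around the closed curve, and we extend it smoothly to $\bT$.

Now apply Lemma \ref{lem:abel} to every coordinate on every interval $[j-1,j]$. For the distinguished direction $n$ we use the functions $f,g$ of the $j$-th gate, and for the other directions $f=g=0$. The radius in the lemma is chosen so large that it covers the images of $\{|t|,|E|,|z|\leq2R\}$ under all partial products of $C$.

Each modification is supported in a slab of width $\cO(\delta)$ around a hyperplane which touches the curve at a turning point. We cut it off outside a fixed small ball around that point. Inside the ball the curve meets the hyperplane only at the centre, so the cutoff acts only at a distance from the curve which is independent of $\delta$. Hence $V$ is still locally separable on a fixed tube. The orbits under consideration stay in this tube, since their distance from $q_*$ tends to zero with $\delta$.\\
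{\bf (Propagation):}
Microlocally the propagator depends only on the potential near the classical orbit. On short time steps it is therefore a tensor product of one-dimensional propagators. By (\ref{target}) and the choice of $h$ and $\eta$, the $j$-th unit of time produces the $j$-th gate, up to a translation and a constant phase. Thus
\begin{equation}\label{period}
e^{-iT_0H^\hbar/\hbar}W_0\equiv e^{i\phi}\cT_\ell W_0C+\cO(h^M)\qquad\mbox{on }\{|t|,|E|,|z|\leq R\},
\end{equation}
and the corresponding canonical maps coincide. With $\chi\in C_0^\infty((-1,1))$ of integral one, put
\[W:=\int_{-2R}^{\Theta+2R}e^{-i\delta\tau H^\hbar/\hbar}\,W_0\,\chi(t)\,e^{i\tau E/h}\,d\tau .\]
Since $H^\hbar=H_0$ near $q=0$, we have $W\equiv e^{-i\delta\tau H^\hbar/\hbar}W_0e^{i\tau E/h}$ at the points of $\cZ$ with $t=\tau$. This defines $\kappa$ and gives item 1. Taking $\tau$ near $\Theta$, item 2 follows from (\ref{period}).

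The position of $\kappa(t,E,z)$ is $q_*(\delta t)+o(1)$ as $\delta\searrow0$. Since the closed curve is embedded, item 3 holds. For the same reason two points with equal image under $\kappa$ have $\delta|t-t'|=o(1)$. Flowing back to the region where $H=H_0$, we see that they coincide. \hfill$\Box$

\begin{remark}{\rm
After composition with cutoffs we may assume that $W$ and $H^\hbar W$ are uniformly bounded, and that all $Wu$ are supported in a fixed bounded set.}
\end{remark}

\section{Circuits on Quotients}
Let $G$ be the group of triangular affine maps of $\bR^n$. Its elements are circuits. Suppose that a subgroup $\Gamma\subset G$ acts freely and properly discontinuously on an open set $\tilde\cM\subset\bR^{2n}$. We call $\cM:=\Gamma\backslash\tilde\cM$ a {\em quotient}, and the local inverses of the projection its {\em charts}. Open subsets of quotients and their products with $\bR^{2m}$ are quotients, and so is $\bR^{2n}$.

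A {\em local circuit} $\cM\to\cM'$ is given by a cover of $\cM$ by charts and, for each chart, a circuit which maps it into a chart of $\cM'$. On overlaps these circuits must agree in the sense $\equiv$, after composition with the elements of $\Gamma$ and $\Gamma'$ which change the charts. Local circuits agreeing in this sense are identified. They can be composed, and the bijective ones of $\cM$ form a group. An example is a circuit which normalizes $\Gamma$ and preserves $\tilde\cM$.

A circuit is {\em supported} in a closed set if it is $\equiv1$ at all other points of $\bR^{2n}$. If this set is a compact subset of a chart, the circuit defines a bijective local circuit of $\cM$, equal to the identity elsewhere. Given an open cover of $\cM$, we call it {\em small} if moreover its support lies in one member of the cover.

The momentum conjugate to an auxiliary variable $b$ is denoted by $b^*$.

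\begin{lemma}\label{lem:dense}
Fix an open cover of $\cM\times\bR^2$, a compact subset $K$, and a smooth Hamiltonian $F$ with complete flow. Then the time-one map of $F$ is on $K$ a uniform limit of canonical maps of products of small circuits.
\end{lemma}
{\bf Proof.}
Let $(b,b^*)$ be the coordinates of $\bR^2$, and $m$ the dimension of $\cM\times\bR^2$. Changing $F$ away from the orbit segments starting in $K$, we may assume $F=\partial_b^m\mu$ with $\mu\in C_0^\infty$.

Bases are dense among $m$-tuples of vectors. So $\partial_b^m$ is a finite linear combination of products of $m$ linearly independent constant vector fields. By a partition of unity, $F$ is thus a finite sum of terms
\[\{l_1,\{l_2,\ldots\{l_m,\mu\}\ldots\}\},\]
where $(l_j)$ belongs to a fixed finite set of bases of linear forms, and $\mu$ now has arbitrarily small support in a chart. Choose $f_j\in C_0^\infty(\bR)$ with $f_j'=1$ on $l_j(\supp\mu)$, such that the box $\bigcap_jl_j^{-1}(\supp f_j)$ lies in the chart and in a member of the cover. Then the term equals
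\begin{equation}\label{bracket}
\{f_1(l_1),\{f_2(l_2),\ldots\{f_m(l_m),\mu\}\ldots\}\}.
\end{equation}
This expression is supported in the box, whatever $\mu$ is. With an error that is small in $C^1$ we may therefore replace $\mu$ by a trigonometric polynomial, that is, by a sum of functions $f_0(l_0)$ with bounded derivatives.

For $\mu=f_0(l_0)$ form the iterated group commutator of the gates $e^{\pm i\tau f_j(l_j)/h}$, $0\leq j\leq m$. With suitable signs its canonical map is ${\rm id}+\tau^{m+1}X+\cO(\tau^{m+2})$, $X$ being the Hamiltonian vector field of (\ref{bracket}). The commutator of two circuits which move points by $\cO(\tau)$ is supported within distance $\cO(\tau)$ of the support of either one. So the iterated commutator is supported near the box, and is small. Euler's polygon method finishes the proof. \hfill$\Box$\\[2mm]
Approximation now yields exact identities. Call a bijective local circuit $\Psi$ of $\cM$ {\em fragmentable} if, for every open cover and every compact $K$, it agrees on $K$ with a product of small circuits.

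\begin{lemma}\label{lem:frag}
\begin{enumerate}
\item The fragmentable local circuits form a normal subgroup.
\item If $\Psi$ is fragmentable, $K\subset\cM$ is compact and $J:\cM\to\bR^{2n}$ is an injective local circuit, then there is a circuit $C$ with $CJ\equiv J\Psi$ on $K$.
\item Let $P$ be a real polynomial in commuting linear forms which commutes with $\Gamma$, and whose flow preserves $\tilde\cM$. Then $e^{iP/h}$ is fragmentable on $\cM\times\bR^2$.
\end{enumerate}
\end{lemma}
{\bf Proof.}\\
{\bf (ad 1 and 2):} The group property is clear. Let $J$ be any injective local circuit, and refine the cover so that on each member $J$ is given by a single circuit $J_0$. If $Q$ is small, then on the range of $J$ the conjugate $JQJ^{-1}$ is given by the circuit $J_0QJ_0^{-1}$, which is supported in $J(\supp Q)$. Both claims follow.\\
{\bf (ad 3):} We first treat $e^{ib/h}$. On $K$ it agrees with $\Psi:=e^{if(b)/h}$ for some $f\in C_0^\infty(\bR)$. Lemma \ref{lem:dense}, applied to a large translation of $b$, gives a product $Q$ of small circuits which moves $K$ off the support of $\Psi$. Then
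\[\Psi\equiv(\Psi Q^{-1}\Psi^{-1})\,Q\qquad\mbox{on }K.\]
If $Q$ is constructed for a fine enough cover, the r.h.s.\ is a product of small circuits. So $e^{ib/h}$ is fragmentable. By item 1 the same is true of
\[e^{iP/h}=e^{-ib/h}\cdot e^{ib^*P/h}\,e^{ib/h}\,e^{-ib^*P/h}.\]
\hfill$\Box$

\begin{lemma}\label{lem:embed}
Let $K$ be a compact subset of a quotient $\cM$. For all large $m$ there is an injective local circuit from a neighbourhood of $K\times\{0\}$ in $\cM\times\bR^{2m}$ to $\bR^{2(n+m)}$.
\end{lemma}
{\bf Proof.}
Cover $K$ by relatively compact charts $\iota_i:U_i\to\tilde\cM$, $i=1,\ldots,r$, with connected pairwise intersections. Then $\iota_i=\gamma_{ij}\iota_j$ on $U_i\cap U_j$, with constant $\gamma_{ij}\in\Gamma$.

We identify $G$ with the Euclidean space of its coefficients, and introduce auxiliary position variables $c\in\bR^r$ and $g_0,\ldots,g_r\in G$. Further ones can be added at will. The maps
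\[Y:(x,g_0)\mapsto(g_0^{-1}x,g_0)\qquad\mbox{and}\qquad\hat\gamma:g_0\mapsto\gamma g_0\quad(\gamma\in\Gamma)\]
are triangular and polynomial, hence circuits. They satisfy
\begin{equation}\label{equiv}
Y\gamma=\hat\gamma\,Y\hat\gamma^{-1}.
\end{equation}

Next we need circuits $X_k$ which act only on $(c_k,g_0,g_k)$, commute with $c_k$, and satisfy on a large bounded set
\begin{equation}\label{switch}
X_k\equiv1\quad(c_k\leq\tfrac13),\qquad X_k\equiv\big[(g_0,g_k)\mapsto(g_k,-g_0)\big]\quad(c_k\geq\tfrac23).
\end{equation}
The exchange in (\ref{switch}) is a product of three linear shears $e^{iP/h}$. Choose $f$ with $f'=0$ on $(-\infty,0.4]$ and $f'=1$ on $[0.6,\infty)$, and replace each $P$ by
\[\big(f(c_k+\vep P)-f(c_k)\big)/\vep .\]
This gives circuits, since $e^{i\vep c_k^*P/h}$ conjugates $c_k$ to $c_k+\vep P$. As $\vep\searrow0$, (\ref{switch}) becomes valid on any given bounded set, and the canonical maps converge locally uniformly. So all points visited by the finitely many products used below stay in a bounded set independent of $\vep$. We fix $\vep$ so that (\ref{switch}) holds there.

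Put $A(c):=\{k\mid c_k\geq\frac14\}$. Let $\Omega$ be the open set of those $(z,w)\in\cM\times\bR^{2m}$ for which
\[|w|<r+1,\qquad\max_kc_k>\tfrac34,\qquad z\in U_k\mbox{ for all }k\in A(c).\]
Near such a point we define, in any chart $\iota_i$ around $z$,
\[J_i:=Q_i^{-1}YQ_i,\qquad Q_i:=\prod_{k\in A(c)}\hat\gamma_{ik}X_k\hat\gamma_{ik}^{-1},\]
the factors with smaller $k$ acting first. By (\ref{switch}), the changes of $A(c)$ do not affect $J_i$.

The circuit $J_i$ does not act on $g_0$. To see this, pick $k$ with $c_k>\frac34$. The conjugate of $Y$ by the factors with index larger than $k$ acts only on $x$, $g_0$ and the variables $c_{k'},g_{k'}$ with $k'>k$. Conjugation by the $k$-th factor puts $g_k$ in the place of $g_0$ in this list. The result commutes with the remaining factors.

Since $Q_i=\hat\gamma_{ij}Q_j\hat\gamma_{ij}^{-1}$, it now follows from (\ref{equiv}) that
\[J_i\gamma_{ij}=\hat\gamma_{ij}J_j\hat\gamma_{ij}^{-1}\equiv J_j .\]
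So the $J_i$ define a local circuit $J:\Omega\to\bR^{2(n+m)}$. It preserves $c$. Two points of $\Omega$ with the same $c$ lie in a common chart and are mapped by the same circuit. Thus $J$ is injective.

Finally choose $\chi_k\in C_0^\infty(U_k,[0,1])$ with $\max_k\chi_k=1$ on $K$. The time-one map of $\sum_kc_k^*\chi_k(z)$ sends $K\times\{0\}$ into $\Omega$. By Lemma \ref{lem:dense} some product $Q$ of small circuits does the same, and $JQ$ is the required local circuit. \hfill$\Box$

\section{Diffusion of a First Integral}
\begin{theorem}\label{thm:model}
For every large $N$ there are an extended circuit $C$, a bounded open set $\Omega\subset\bR^{2N}$, a compact set $K\subset\Omega$, a bounded function $I\in C^\infty(\Omega)$ and $\vep_0\in(0,1)$ with the following properties.
\begin{enumerate}
\item For $|E|\leq2$ and $z\in\Omega$ the canonical map of $C$ is
\[(t,E,z)\mapsto\big(t+I(z),E,C(E)z\big).\]
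The map $C(E)$ preserves $\Omega$, $K$, $I$ and a function $\chi_K\in C_0^\infty(\Omega,[0,1])$ which equals one near $K$.
\item For every $\eta>0$ there are $c>0$ and integers $T\asymp h^{-4}$ such that for small $h$ and $|E'|\leq1$ there is a subspace $\cG(E')\subset L^2(\bR^N)$ of finite dimension at least $ch^{-N}$, as follows. For $u\in\cG(E')$ and $|E-E'|\leq h^{9/2}$ the vector $C(E)^nu$ is localized
\[\begin{array}{ll}
\mbox{in }K&\mbox{for }|n|\leq3T,\\
\mbox{in }K_1:=K\cap\{|I|\leq1\}&\mbox{for }n=0,\\
\mbox{in }K_2:=K\cap\{I\geq2\}&\mbox{for }|n-T|\leq\vep_0T,
\end{array}\]
uniformly in $E',E,n$ and $u$.
\end{enumerate}
\end{theorem}
{\bf Proof.}\\
{\bf (The model):}
We use the position variables
\[(s,a,y,\theta,\vth)\in\bR\times\bR^9\times\bR^9\times\bR^9\times\bR\]
and write $L_j:=\theta_j^*$, $I:=\vth^*$. Let $\Gamma_0$ be generated by the integer translations of $(a,y,\theta,\vth)$ and by the shears $\theta_j\mapsto\theta_j+a_j$ and $\theta_j\mapsto\theta_j+y_j$. The shears translate $a_j^*$ and $y_j^*$ by $-L_j$. So $\Gamma_0$ acts freely and properly discontinuously where all $L_j>0$. The triangular map
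\[A:\quad y\mapsto y+a,\qquad\vth\mapsto\vth+\sum_jy_j\]
normalizes $\Gamma_0$. Our model is the $\Gamma_0$--quotient of
\begin{equation}\label{model}
U(E):=e^{-iEI/h}AB,\qquad B:=\exp\Big(\frac{i\eta h}{2\pi}\sin(2\pi\vth)\Big).
\end{equation}
The canonical map of $B$ is the identity, so $I$ is classically conserved.\\
{\bf (ad 1):}
Let $\Gamma$ be generated by $\Gamma_0$ and the product of $A$ with $s\mapsto s-1$. In the quotient of $\{L_j>0\}$ by $\Gamma$ the set
\[\{1\leq L_j\leq4,\ |I|\leq I_0+1,\ |s^*|\leq1\}\]
is compact. Here $I_0$ is an absolute constant, fixed below. Let $\cM$ be the product of its interior, of a small ball in $\bR^{2m}$, and of two planes with coordinates $(b_1,b_1^*)$, $(b_2,b_2^*)$. Lemma \ref{lem:embed} gives an injective local circuit $J:\cM\to\bR^{2N}$, which we let act trivially on the two planes.

The open subset $\cM_0:=\{|s|<\eh\}$ of $\cM$ is a quotient by $\Gamma_0$, and on it the translation $e^{-is^*/h}$ coincides with $A$. We apply Lemma \ref{lem:frag}, with the second plane as auxiliary plane. It shows that $e^{-is^*/h}$ is fragmentable on $\cM$, and that $e^{ib_1^*I/h}$ and $e^{iI/(2h)}$ are fragmentable on $\cM_0$. By normality so is
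\[B=B^{1/2}\,e^{iI/(2h)}\,B^{-1/2}\cdot e^{-iI/(2h)} .\]
Hence there are circuits $C_1,C_2$ with $C_1J\equiv JAB$ and $C_2J\equiv Je^{ib_1^*I/h}$ on any prescribed compact subset of $\cM_0$. Their construction does not depend on $\eta$. We put
\[C:=e^{iEb_1/h}\,C_2\,e^{-iEb_1/h}\,C_2^{-1}\,C_1 .\]

Collect $s,s^*$ and all auxiliary coordinates in a vector $w$, and let
\[K_0:=\{2\leq L_j\leq3,\ |I|\leq I_0,\ |w|\leq\rho\}\subset\cM_0\]
with a small $\rho>0$. Let $\Omega_0$ be a slightly larger open set of the same form. The canonical map of $U(E)$ preserves $L$, $I$ and $w$. Since
\[e^{iEb_1/h}\,e^{ib_1^*I/h}\,e^{-iEb_1/h}\,e^{-ib_1^*I/h}=e^{-iEI/h},\]
we can arrange that
\begin{equation}\label{intertwine}
C(E)J\equiv JU(E)\qquad\mbox{on }\overline{\Omega_0},\mbox{ uniformly for }|E|\leq2 .
\end{equation}
The same identity shows that $t$ is shifted by $I$. Item 1 follows with $\Omega:=J(\Omega_0)$ and $K:=J(K_0)$, if we transport $I$ by $J$ and take for $\chi_K$ a function of $(L,I,w)$.\\
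{\bf (Invariant distributions):}
Let ${\bf N}\in\bN^9$ with $2\pi hN_j\in[2,3]$, and let $a_j,y_j\in N_j^{-1}\bZ/\bZ$. Denote by $\Delta_{{\bf N},a,y}$ the product of $e^{2\pi i{\bf N}\cdot\theta}$ with the $\bZ^{18}$--periodic Dirac comb through $(a,y)$. We consider the distributions
\begin{equation}\label{states}
u=\sum_{{\bf N},a,y}\Delta_{{\bf N},a,y}\otimes\psi_{{\bf N},a,y},\qquad|u|^2:=\sum_{{\bf N},a,y}\|\psi_{{\bf N},a,y}\|^2,
\end{equation}
where the functions $\psi\in L^2(\bR/\bZ\times\bR^{N-28})$ are localized in $\{|I|\leq I_0,\,|w|\leq\rho\}$. They are $\Gamma_0$--invariant, and their semiclassical wave front sets lie over $K_0$.

Choose finitely many $\chi_i\in C_0^\infty(\Omega)$ with sum one near $K$, such that $J$ is given by a single circuit $J_i$ over a neighbourhood of $\supp\chi_i$, and put
\[\cJ u:=\sum_i\Op(\chi_i)J_iu\in L^2(\bR^N).\]
By $\Gamma_0$--invariance the $J_iu$ agree microlocally on overlaps. So $\cJ u$ equals $J_iu$ microlocally in each chart, and $\cJ$ transports localization by $J$. If $U(E)u$ is of the form (\ref{states}) as well, (\ref{intertwine}) gives
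\begin{equation}\label{step}
C(E)\cJ u=\cJ U(E)u+\cO(h^\infty)|u| .
\end{equation}
Moreover, for some $m_0$ and small $h$,
\begin{equation}\label{lower}
\|\cJ u\|\geq h^{m_0}|u| .
\end{equation}
To see this, take $\chi\in C_0^\infty(\bR)$ whose integer translates have sum one. Its Fourier transform $\hat\chi$ is one at $0$ and vanishes at the other integers. Pairing $u$ with the function
\[\chi(\vth)\,\psi_{{\bf N},a,y}\prod_j\hat\chi\big(N_j(a_j'-a_j)\big)\,\hat\chi\big(N_j(y_j'-y_j)\big)\,\chi(\theta_j)\,e^{2\pi iN_j\theta_j}\]
of $(a',y',\theta,\vth,\ldots)$ gives $\|\psi_{{\bf N},a,y}\|^2$. For $a,y\in[0,1)^9$ these test functions are localized in a fixed compact set, on which $u$ is microlocally $\cO(\|\cJ u\|)+\cO(h^\infty)|u|$. As there are only $\cO(h^{-27})$ indices, (\ref{lower}) follows.\\
{\bf (Weyl sums):}
The operator $U(E)^n$ maps $\Delta_{{\bf N},a,y}\otimes\psi$ to $\Delta_{{\bf N},a,y+na}\otimes\psi_n$, where $\psi_n$ is a translate in $\vth$ of
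\begin{equation}\label{psin}
\exp\Big(\frac{i\eta h}{2\pi}\,{\rm Im}\big(e^{2\pi i\vth}\Sigma_n\big)\Big)\psi .
\end{equation}
Here $\Sigma_0:=0$ and, with $\bar a:=\sum_ja_j$ and $\bar y:=\sum_jy_j$,
\[\Sigma_{n+1}-\Sigma_n:=\exp\Big(2\pi i\Big(n(\bar y+E)+\tbinom n2\bar a\Big)\Big)\qquad(n\in\bZ).\]
Put $T:=\lceil(16/(\eta h^2))^2\rceil$.

The least common multiple $Q$ of the $N_j$ is at least $\prod_jN_j/\prod_{i<j}\gcd(N_i,N_j)$, and the proportion of pairs with $\gcd(N_i,N_j)>g$ is $\cO(1/g)$. So $Q\geq ch^{-9}\gg T^2$ for at least half of the ${\bf N}$. Fix such an ${\bf N}$, let $E=E'$, and denote by $\langle\cdot\rangle$ the mean over $(a,y)$.

The pair $(\bar a,\bar y)$ is uniformly distributed on $(Q^{-1}\bZ/\bZ)^2$. For $|n_i|\leq3T$ the congruences
\[n_1+n_2\equiv n_3+n_4,\qquad\tbinom{n_1}2+\tbinom{n_2}2\equiv\tbinom{n_3}2+\tbinom{n_4}2\pmod Q\]
are equalities, and force $\{n_1,n_2\}=\{n_3,n_4\}$. Therefore
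\[\langle|\Sigma_T|^2\rangle=T,\qquad\langle|\Sigma_n-\Sigma_{n'}|^4\rangle\leq2|n-n'|^2\qquad(|n|,|n'|\leq3T).\]
By the Paley--Zygmund inequality $|\Sigma_T|\geq\eh\sqrt T$ with probability at least $9/32$.

In an interval of length $T'$, the largest increment of $\Sigma$ over a dyadic subinterval of length about $2^{-k}T'$ has $L^4$ norm $\cO(2^{-k/4}\sqrt{T'})$. Summing over $k$, the oscillation of $\Sigma$ on the interval has $L^4$ norm $\cO(\sqrt{T'})$. So there are absolute constants $c_0$ and $\vep_0$ such that at least a quarter of the $(a,y)$ satisfy
\begin{equation}\label{good}
|\Sigma_T|\geq\eh\sqrt T,\qquad\max_{|n|\leq3T}|\Sigma_n|\leq c_0\sqrt T,\qquad\max_{|n-T|\leq\vep_0T}|\Sigma_n-\Sigma_T|\leq\tfrac18\sqrt T .
\end{equation}
By partial summation, changing $E$ by at most $h^{9/2}$ changes these $\Sigma_n$ only by $\cO(\sqrt h)\sqrt T$. We now fix $I_0:=17c_0+2$.\\
{\bf (ad 2):}
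There are at least $ch^{-27}$ triples $({\bf N},a,y)$ satisfying (\ref{good}). For each of them, the inequality ${\rm Re}(e^{2\pi i\vth}\Sigma_T)\geq\frac34|\Sigma_T|$ defines an arc of fixed length. Choose a space of dimension at least $ch^{27-N}$ of functions $\psi$ which are localized over this arc and in $\{|I|\leq1,\,|w|\leq\rho\}$. One may take the span of the low eigenfunctions of a harmonic oscillator, translated and periodized in $\vth$. Let $\cG(E')$ be the image under $\cJ$ of all the resulting sums (\ref{states}). By (\ref{lower}) its dimension is at least $ch^{-N}$.

For $|n|\leq3T$ the multiplier in (\ref{psin}) is $e^{i\varphi(\vth)/h}$, with $\varphi$ in a bounded subset of $C^\infty$. It shifts $I$ by
\[\varphi'(\vth)=\eta h^2\,{\rm Re}\big(e^{2\pi i\vth}\Sigma_n\big).\]
By (\ref{good}) the modulus of this shift is at most $17c_0$. On the arc and for $|n-T|\leq\vep_0T$, the shift is at least $16(\frac38-\frac18)-o(1)>3$. So $U(E)^nu$ has the three localization properties. They carry over to $C(E)^n\cJ u$ by (\ref{step}), (\ref{lower}) and the unitarity of $C(E)$, since the number of steps is $\cO(h^{-4})$. \hfill$\Box$

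\section{Asymptotic Velocity}
For operators on $L^2(\bR^d)$ which commute with the lattice translations we use the norm
\[\hs X^2:=(2\pi\hbar)^d\int_{\bT^*}\|X(k)\|_{\rm HS}^2\,\frac{dk}{{\rm vol}\,\bT^*}=(2\pi\hbar)^d\,\|{\bf 1}_{\rm cell}X\|_{\rm HS}^2 .\]
By Thm.\ 2.3 of \cite{AK1} the time average $\bv^\hbar$ of $D$ exists, and for almost all $k$ it acts on the eigenspace of $E_n^\hbar(k)$ as $\hbar^{-1}\nabla_kE_n^\hbar(k)$. So $\nu^\hbar$ is $(2\pi\hbar)^d$ times the trace per cell of the joint spectral measure of $(H^\hbar,\bv^\hbar)$. By Cor.\ 2.4 there, $\nu^\hbar$, like $\nu$, is supported in $\{|v|^2\leq2(e-\min V)\}$. The integrand in (\ref{main}) may thus be regarded as a test function of compact support.

For the moment let $d=N+1$. We apply Thm.\ \ref{thm:real} to the circuit of Thm.\ \ref{thm:model}, with
\[M:=10,\qquad r_0:=\sup|I|+1,\qquad R:=\sup_\Omega|z|+r_0+3,\]
and fix $\delta$ so small that $\Theta\geq10R/\vep_0$. This determines $V$.

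Let $\cB\subset\cP$ be the projection of $\kappa(\cZ\cap\{|E|<2,\,z\in\Omega\})$. The orbit of $\kappa(0,E,z)$ arrives at $\cT_\ell\kappa(0,E,C(E)z)$ after the time $\delta(\Theta-I(z))$. Hence $\cB$ is open and invariant, and
\begin{equation}\label{vcl}
\bv=\frac\ell{T_0-\delta I}\qquad\mbox{on }\cB .
\end{equation}
In particular $I$ is a well-defined smooth first integral on $\cB$. For $j=1,2$ choose real $a_j\in C_0^\infty(\cB)$, equal to one near the projection of $\kappa(\cZ\cap\{|E|\leq1,\,z\in K_j\})$, with
\begin{equation}\label{sep}
I<\tfrac43\mbox{ on }\supp a_1,\qquad I>\tfrac53\mbox{ on }\supp a_2 .
\end{equation}
Let $A_j$ be their periodic $\hbar$--quantizations. No classical orbit connects the two supports. Quantum mechanically, a positive proportion of the states makes the transition.

\begin{proposition}\label{prop:leak}
For the times $\tau_\hbar:=TT_0\asymp\hbar^{-4}$
\[\liminf_{\hbar\searrow0}\hs{A_1e^{i\tau_\hbar H^\hbar/\hbar}A_2}>0 .\]
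\end{proposition}
{\bf Proof.}
We call terms {\em negligible} if their operator norm is $\cO(h^\infty)$, uniformly in the parameters $n$ and $\tau$ below. Sums of polynomially many such terms are negligible.\\
{\bf (Initial data):}
Let $\Pi_j$ be the orthogonal projection onto $\cG(jh^{9/2})$. Choose $0\leq\varphi\in C_0^\infty((-1,1))$ whose integer translates have sum one, and let $\Pi$ be the direct integral of
\[\Pi(E):=\sum_{|j|h^{9/2}\leq1/2}\varphi(h^{-9/2}E-j)\,\Pi_j .\]
Then $0\leq\Pi\leq1$ and $\int\tr\Pi(E)\,dE\geq ch^{-N}$. Put
\[\Lambda:=\Op(b)\,\chi(E)\,\chi(t-\Theta/2).\]
Here $\chi\in C_0^\infty((-1,1),[0,1])$ equals one on $[-\frac23,\frac23]$, and the real function $b\in C_0^\infty(\Omega)$ equals one near $K_1$. Its support is so small that $(1-A_1)W\Lambda$ is negligible.

The operator $\Lambda$ is uniformly bounded and has trace norm $\cO(h^{-d})$, whereas
\[\tr(\Lambda^*\Pi\Lambda)=\frac{\|\chi\|^2_{L^2}}{2\pi h}\int\tr\big(\Op(b)\Pi(E)\Op(b)\big)\,dE\geq ch^{-d}.\]
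The eigenvalues below $\vep$ contribute only $\cO(\sqrt\vep\,h^{-d})$ to this trace. So for some $c_1>0$
\begin{equation}\label{many}
\Lambda^*\Pi\Lambda\mbox{ has at least }c_1h^{-d}\mbox{ eigenvalues larger than }c_1 .
\end{equation}
{\bf (Finite speed):}
Since $\partial_E^m\Pi(E)=\cO(h^{-9m/2})$, we have $t^m\Pi\Lambda=\cO(h^{-7m/2})$ for all $m$. Thus $\Pi\Lambda$ is negligible outside $\{|t|\leq h^{-15/4}\}$.

Let $\Xi$ be the product of $\chi(E)$ with the anti-Wick quantization of $\chi_K$. It has norm at most one, and $(1-\Xi)C^n\Pi$ is negligible for $|n|\leq3T$. The operators $C^{\pm1}\Xi$ commute with translations of $t$, and their canonical maps move $t$ by at most $r_0-1$. Up to negligible terms they therefore enlarge the support in $t$ by at most $r_0$. By induction, for $|n|\leq3T$
\begin{equation}\label{speed}
\tC^n\Pi e^{-i\tau E/h}\Lambda\mbox{ is negligible outside }\{|t-\tau+n\Theta|\leq h^{-15/4}+r_0|n|\}.
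\end{equation}
{\bf (Gluing the cells):}
Let $\zeta=\zeta(t)$ increase smoothly from $0$ for $t\leq-1$ to $1$ for $t\geq1$, and put
\[Z:=\zeta-\tC^{-1}\zeta\tC,\qquad\Psi:=\sum_{|n|\leq2T}e^{in\phi}\,\cT_{n\ell}\,WZ\tC^n\Pi .\]
The range of $Z\tC^n\Pi$ is, up to negligible terms, localized in $\cZ\cap\{|E|\leq1,\,z\in K\}$.

For $\|u\|=1$ write $u_n:=\tC^n\Pi u$. Since $0\leq\zeta\leq1$ and $(1-\zeta)\tC^{-1}\zeta u_{n+1}$ is negligible,
\[\|Zu_n\|^2\leq\langle\zeta u_n,u_n\rangle-\langle\zeta u_{n+1},u_{n+1}\rangle+\cO(h^\infty).\]
The sum over $n$ telescopes, and the supports of the terms of $\Psi u$ have bounded overlap. Hence $\|\Psi\|=\cO(1)$.

By item 3 of Thm.\ \ref{thm:real} only $n=0$ contributes to $\Lambda^*W^*\Psi$. As $Z\equiv1$ near $t=\Theta/2$,
\begin{equation}\label{start}
\Lambda^*W^*\Psi=\Lambda^*\Pi+\cO(h^\infty).
\end{equation}
{\bf (Evolution):}
With $\zeta_1:=[E,\zeta]$ we have $[E,Z]=\zeta_1-\tC^{-1}\zeta_1\tC$. By items 1 and 2 of Thm.\ \ref{thm:real}, the $n$-th term of $\delta^{-1}H^\hbar\Psi-\Psi E$ equals
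\[e^{in\phi}\cT_{n\ell}W\zeta_1\tC^n\Pi-e^{i(n+1)\phi}\cT_{(n+1)\ell}W\zeta_1\tC^{n+1}\Pi+\cO(h^M).\]
This sum telescopes, too. By (\ref{speed}) the two boundary terms are negligible when applied to $e^{-i\tau E/h}\Lambda$ with $0\leq\tau\leq T\Theta$. Duhamel's formula gives, with an error $\cO(T^2h^{M-1})=\cO(h)$,
\begin{equation}\label{duhamel}
e^{-i\tau_\hbar H^\hbar/\hbar}\,\Psi\Lambda=\Psi'+\cO(h),\qquad\Psi':=\Psi e^{-iT\Theta E/h}\Lambda .
\end{equation}
By (\ref{speed}) and the choice of $\Theta$, only the terms with $|n-T|\leq\vep_0T$ contribute to $\Psi'$. They are localized over $K_2$, so that $(1-A_2)\Psi'$ is negligible. Together with (\ref{start}) and (\ref{duhamel}) this yields
\[\Lambda^*\Pi\Lambda=\Lambda^*W^*\cdot{\bf 1}_S\,A_1e^{i\tau_\hbar H^\hbar/\hbar}A_2\cdot\Psi'+\cO(h),\]
where $S$ is a finite union of cells containing the supports of all $Wu$. The outer factors are uniformly bounded. By (\ref{many}) the middle factor has at least $c_1h^{-d}$ singular values bounded away from zero. \hfill$\Box$\\[2mm]
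We draw a consequence which will be used twice. Let $X$ be a self-adjoint periodic $\hbar$--pseudodifferential operator, microlocalized in a compact subset of $\cP$, with principal symbol $x$. Let $Y$ be bounded, self-adjoint and periodic, and commute with $H^\hbar$. For a Lipschitz function $g:\bR\to[0,1]$ and all $\tau$
\[\hs{A_1e^{i\tau H^\hbar/\hbar}A_2}\leq\hs{A_1(1-g(Y))}\,\|A_2\|+\|A_1\|\,\hs{g(Y)A_2}.\]
Now $\hs{g(X)-g(Y)}\leq{\rm Lip}(g)\hs{X-Y}$. By the symbolic calculus and polynomial approximation of $g$, the norms of $A_1(1-g(X))$ and $g(X)A_2$ converge to the $L^2(\cP)$ norms of their symbols. So Proposition \ref{prop:leak} gives a constant $c_2>0$, independent of $X$, $Y$ and $g$, with
\begin{equation}\label{obstruct}
{\rm Lip}(g)\liminf_{\hbar\searrow0}\hs{X-Y}\geq c_2-\|a_1(1-g(x))\|_{L^2}-\|a_2\,g(x)\|_{L^2}.
\end{equation}

\begin{theorem}\label{thm:main}
There is a $d_0$ such that for every $d\geq d_0$ and every lattice $\cL\subset\bR^d$ there are $V\in C^\infty(\bT,\bR)$ and $\Eth\in\bR$ with the following property. If $f\geq0$ is continuous, has compact support and does not vanish identically on $(\Eth,\infty)$, then
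\[\limsup_{\hbar\searrow0}\int_{\bR^{d+1}}f(e)|v|^2\,d\nu^\hbar(e,v)<\int_{\bR^{d+1}}f(e)|v|^2\,d\nu(e,v).\]
In particular $\nu^\hbar$ does not converge to $\nu$ along any sequence $\hbar\searrow0$.
\end{theorem}
{\bf Proof.}
We first stay with $d=N+1$ and the potential above. Use orthonormal coordinates whose first axis points along $\ell$, and put
\[\Delta_j(f):=\liminf_{\hbar\searrow0}\int f(e)\,v_j^2\,d(\nu-\nu^\hbar).\]
For real $\chi\in C_0^\infty(\bR)$ and $\tau>0$ consider
\[X_\tau:=\frac1\tau\int_0^\tau e^{isH^\hbar/\hbar}\chi(H^\hbar)D_j\chi(H^\hbar)e^{-isH^\hbar/\hbar}\,ds,\qquad Y:=\chi(H^\hbar)^2\,\bv_j^\hbar .\]
For almost all $k$ these are Hermitian operators of finite rank, and $Y(k)$ is the time average of $X_\tau(k)$. So (\ref{pyth}) gives
\[\hs{X_\tau-Y}^2=\hs{X_\tau}^2-\int\chi(e)^4v_j^2\,d\nu^\hbar .\]
By Egorov's theorem $X_\tau$ has the principal symbol
\[x_\tau:=\chi(H)^2\,\frac1\tau\int_0^\tau p_j\circ\Phi^s\,ds,\]
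and $\hs{X_\tau}\to\|x_\tau\|_{L^2}$. By Birkhoff's theorem $x_\tau\to\chi(H)^2\bv_j$ as $\tau\to\infty$, boundedly and almost everywhere. Therefore
\begin{equation}\label{defect}
\Delta_j(\chi^4)=\lim_{\tau\to\infty}\liminf_{\hbar\searrow0}\hs{X_\tau-Y}^2\geq0 .
\end{equation}
By uniform approximation $\Delta_j(f)\geq0$ for all continuous $f\geq0$ of compact support.

Now let $j=1$ and $\chi=1$ on $[-2\delta,2\delta]$, an interval which contains $H(\cB)$. By (\ref{vcl}) and (\ref{sep}) there is a Lipschitz function $g$ with $g(\bv_1)=1$ on $\supp a_1$ and $g(\bv_1)=0$ on $\supp a_2$. For $x=x_\tau$ the last two terms in (\ref{obstruct}) then tend to zero as $\tau\to\infty$. So (\ref{defect}) gives $\Delta_1(\chi^4)>0$. Since $\Delta_1$ is superadditive, (\ref{main}) holds for every $f\geq0$ which is positive on $[-2\delta,2\delta]$.

Finally let $d\geq d_0:=N+2$. Split $q=(q',q'')$ orthogonally, where $q''$ ranges over a subspace of dimension $d-N-1$ which is spanned by lattice vectors. The projection of $\cL$ to the $q'$--space is a lattice. Let $V'$ be the potential constructed for it, with measures $\nu'$ and $\nu'^{\,\hbar}$, and put $V(q):=V'(q')$, $\Eth:=2\delta$.

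The motion in $q''$ is free. Up to a common constant factor, $\nu$ and $\nu^\hbar$ are thus the images of $\nu'\otimes dp''$ and $\nu'^{\,\hbar}\otimes dp''$ under
\[(e,v',p'')\mapsto\big(e+\eh|p''|^2,v',p''\big).\]
Integration over $p''$ turns $f(e)|v|^2$ into $f_0(e)|v'|^2+f_2(e)$, where
\[f_m(e):=\int f\big(e+\eh|p''|^2\big)\,|p''|^m\,dp''.\]
These functions vanish for large $e$, and only $e\geq\min V$ matters. The contribution of $f_2$ has the classical limit by Weyl's law. The function $f_0$ is positive on $(-\infty,\Eth]$, so the first part of the proof applies to it. \hfill$\Box$

\begin{remark}{\rm
Replacing $V$ by $\vep V$ only rescales energy, velocity and $\hbar$. So in a given window of positive energies the conjecture fails for potentials which are arbitrarily small in $C^\infty$.}
\end{remark}

\section{Beyond Group Velocities}
Proposition \ref{prop:leak} also restricts the shape of the eigenfunctions. Let $\psi_n^\hbar(k)$ be any measurable choice of orthonormal bases of Bloch eigenfunctions.

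\begin{theorem}\label{thm:eigen}
For every $d\geq d_0$ and every lattice there are $V\in C^\infty(\bT,\bR)$, a real first integral $x\in C_0^\infty(\cP)$ which is even in $p$, and $c>0$, such that the following holds for $X:=\Op_\hbar(x)$ and all small $\hbar$. The set of $(n,k)$ with $|E_n^\hbar(k)|\leq1$ and
\[\inf_{\mu\in\bR}\big\|(X(k)-\mu)\,\psi_n^\hbar(k)\big\|\geq c\]
has $\lambda^\hbar$--measure at least $c$.
\end{theorem}
{\bf Proof.}
Take $N=d-1$ and the potential of Proposition \ref{prop:leak}, with $\delta<\frac14$. By item 3 of Thm.\ \ref{thm:real} the invariant function $\chi_K$ is well defined on $\cB$. Let $x$ be $\chi_KI$ times a cutoff in $E$, symmetrized under $p\mapsto-p$ by adding its reflection. The two supports are disjoint by (\ref{vcl}). We may assume that the $a_j$ have been chosen with $x=I$ on their supports.

Let $Y(k)$ be the diagonal part of $X(k)$ in the given basis. By (\ref{sep}) there is a $g$ for which the last two terms in (\ref{obstruct}) vanish. Hence
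\[\int\inf_\mu\big\|(X(k)-\mu)\psi_n^\hbar(k)\big\|^2\,d\lambda^\hbar=\hs{X-Y}^2\]
stays away from zero. The integrand is bounded, the contribution of $|E_n^\hbar(k)|>1$ is $\cO(\hbar^\infty)$, and the remaining set has bounded measure. \hfill$\Box$\\[2mm]
The first integral $x$ has positive variance with respect to every semiclassical measure of these eigenfunctions. None of these measures is therefore carried by one ergodic component, or by one component and its time reverse. So the condensation principle of Percival and Berry does not hold for all Schr\"odinger operators, even after averaging over the quasimomentum. Likewise, the approach to (\ref{conj}) through joint quasimodes, proposed in Sect.\ 6 of \cite{AK2}, cannot succeed for all potentials.

Our examples are of a special kind. The dimension $d_0$ depends on the number of charts in Lemma \ref{lem:embed}. It is large, and we have not computed it. The potentials are not analytic, and we do not claim that the effect survives their perturbation. The mechanism needs the diffusion time $\hbar^{-4}$ to be at most of the order of the Heisenberg time $\hbar^{1-d}$, so a counterexample for $d=2$ or $3$ would have to rest on a different one. Whether (\ref{conj}) holds in these dimensions, for analytic potentials, or for generic ones, is not decided here.

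\end{document}
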